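# Boundary blowup without symmetry for the Boussinesq, axisymmetric Euler and inhomogeneous Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Hou proved that some reflection-symmetric $C^{1,\alpha}$ data blow up for the Boussinesq equations in the half-plane and for the axisymmetric Euler equations in a cylinder. We prove blowup in general smooth domains, on arbitrary smooth backgrounds, with no reflection symmetry. Every datum in an explicit ball of the unweighted space $C^{1,\alpha}$ blows up, provided it satisfies one linear condition. We determine the blowup rates and the singular set. The proof also gives blowup for the unforced two-dimensional inhomogeneous Euler equations.

## 1. Introduction

### 1.1 Previous results

Building on Elgindi [11], Chen and Hou [1] proved blowup from $C^{1,\alpha}$ data, with $\alpha$ small, for the Boussinesq equations in the half-plane and the axisymmetric Euler equations in a periodic cylinder; see also [2]. They later reached smooth data by a computer-assisted proof [3]. These results use a straight wall and a reflection symmetry. Their stability statements hold within the symmetry class, in singularly weighted norms around an approximate self-similar profile. Elgindi and Jeong [4] treated domains with corners, and Elgindi and Pasqualotto [5] treated $C^{1,\alpha}$ data without boundary.

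In 2026, multiscale cascades produced interior blowup from smooth data without forcing. This was done for 3D Euler [6, 7], for Boussinesq [8], [9, Theorem 1.4], and for axisymmetric Euler with swirl [9, 10]. In [9] the initial planar or meridional velocity is arbitrary, and a scalar that is small in $L^\infty$ is constructed for it. I know of no stability result for these constructions. Stability results for singularities on the symmetry axis, in classes adapted to the profile, appear in [12–15]. For the 2D inhomogeneous Euler equations, blowup is known with a force [16]. I know of no unforced example in a smooth domain.

Thus the regularity of the data in [1] has already been improved as far as possible. This paper removes the restrictions on geometry, symmetry, background and stability topology.

### 1.2 Setting

Write $D_t=\partial_t+u\cdot\nabla$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\partial_2u_1-\partial_1u_2$. We consider three systems. In each, the velocity is tangent to the wall and has finite energy.

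* **(Bq)** $D_tu+\nabla p=-\theta e_2$, $D_t\theta=0$, $\operatorname{div}u=0$, in a smooth bounded domain $D\subset\mathbb R^2$ or the upper half-plane.
* **(In)** $\theta D_tu+\nabla p=0$, $D_t\theta=0$, $\operatorname{div}u=0$, $\theta>0$, in a smooth bounded domain $D\subset\mathbb R^2$.
* **(Ax)** The axisymmetric 3D Euler equations in a smooth bounded solid of revolution or a periodic cylinder. Here $D$ is the meridional section with coordinates $(R,z)$, $u=(u^R,u^z)$, and $\theta=Ru^\phi$ is the angular momentum.

Let $n$ be the inward normal, $\tau$ the unit tangent with $n=\tau^\perp$, and $k$ the curvature, so that $\tau'=kn$. Each system gives
$$D_t\zeta=g\cdot\nabla\theta,\qquad D_t\theta=0,\qquad \omega=b\zeta,\tag{1.1}$$
with the following coefficients.

| | $b$ | $g$ | $\gamma:=g\cdot\tau$ on the wall |
|---|---|---|---|
| (Bq) | $1$ | $e_1$ | $n\cdot e_2$ |
| (In) | $1$ | $\theta^{-2}\nabla^\perp p$ | $k\lvert u\rvert^2/\theta$ |
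| (Ax) | $R$ | $2\theta R^{-4}e_z$ | $2\theta R^{-4}\,\tau\cdot e_z$ |

For (In) we used $D_tu\cdot n=k|u|^2$ on the wall.

Fix a compact set $Q_0\subset\overline D$, disjoint from the axis in case (Ax). Data are *admissible* if they satisfy the constraints of the system and $\omega_0,\theta_0$ are supported in $Q_0$. For bounded $D$ in (Bq) and (In), one may take $Q_0=\overline D$.

As in [1], we use the classical local theory in Hölder spaces (see [20–22]). Admissible $C^{1,\alpha}$ data have a unique maximal solution on an interval $[0,T)$, with $u,\theta,\nabla p$ bounded in $C^{1,\alpha}$ on compact subintervals. If $T<\infty$, the $C^{1,\alpha}$ norm of $(u,\theta)$ is unbounded.

### 1.3 Results

Let $(\bar u,\bar\theta)$ be any smooth admissible datum. Let $x_0$ be a wall point and $c$ a real number such that
$$\partial_\tau\bar\theta(x_0)=0,\qquad c\,\gamma(x_0)>0,$$
where $\gamma$ is computed from $(\bar u,\bar\theta)$. Let $0\le\chi\le1$ be a smooth cutoff on $\overline D$, equal to $1$ near $x_0$ and supported in $Q_0\cap B(x_0,1)$. In case (In), take its support small enough that $|c|\chi|x-x_0|<\bar\theta$.

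**Theorem 1.** *There are $\alpha_0>0$ and $C$ such that the following holds for $0<\alpha<\alpha_0$. Every admissible datum with*
$$\|u_0-\bar u\|_{C^{1,\alpha}}+\big\|\theta_0-\bar\theta-c\chi|x-x_0|^{1+\alpha}\big\|_{C^{1,\alpha}}\le\alpha\tag{1.2}$$
*and $\partial_\tau\theta_0(x_0)=0$ blows up in finite time $T$. With comparison constants independent of $\alpha$ and of the datum:*

1. *$T\asymp\sqrt\alpha$.*
2. *For $T-\alpha\le t<T$,*
$$\|\nabla u\|_\infty\asymp\frac1{T-t},\qquad\|\omega\|_\infty\asymp\frac{\alpha}{T-t},\qquad\|\nabla\theta\|_\infty\asymp\frac{\alpha}{(T-t)^2}.$$
3. *Let $X(t)$ be the trajectory of $x_0$. Outside any neighbourhood of $X(T)$, the solution stays bounded in $C^{1,\alpha}$. Moreover $|\nabla u|+|\nabla\theta|\le C_\alpha(1+|x-X(t)|^{-C\alpha})$ for all $t<T$.*

The blowup therefore has codimension at most one in $C^{1,\alpha}$. Any continuous path of admissible data in the ball (1.2) along which $\partial_\tau\theta_0(x_0)$ changes sign contains a blowup datum.

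**Corollary 2 (open set).** *In the domains and symmetry classes of [1], for all small $\alpha$, the admissible blowup data contain an open ball of $C^{1,\alpha}$.*

*Proof.* Take $x_0$ on the symmetry line, $\chi$ symmetric, $\bar u=0$, $\bar\theta=\chi$ and $c=1$. Even functions $\theta_0$ satisfy $\partial_\tau\theta_0(x_0)=0$ automatically. ∎

**Corollary 3 (density).** *Suppose that the wall contains no vertical segment in case (Bq), no straight segment in case (In), and no segment $z=\mathrm{const}$ in case (Ax). Then every smooth admissible datum is a $C^1$ limit of data that blow up, with lifespans tending to zero. Each of these data lies in some $C^{1,\alpha}$ and is smooth off one wall point of $\overline D$.*

This covers the disc for (Bq) and (In), the half-plane for (Bq), and the ball and the cylinder for (Ax).

*Proof.* The restriction of $\bar\theta$ to the wall has a critical point. Arbitrarily near it there are wall points $x_0$ where $n\cdot e_2$, $k$ or $\tau\cdot e_z$, respectively, is nonzero. Enlarge $Q_0$ if necessary. Subtract from $\bar\theta$ the small function $\partial_\tau\bar\theta(x_0)\,\tau(x_0)\cdot(x-x_0)$, times a fixed cutoff. A further small smooth change gives $\bar u(x_0)\ne0$ in case (In) and $\bar\theta(x_0)\neq0$ in case (Ax). Apply Theorem 1 with $|c|$ small and then $\alpha$ small. ∎

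The theorem requires small $\alpha$. Unlike the Boussinesq theorem of [1], it does not assert convergence to a self-similar profile. I do not know whether the linear condition can be dropped.

### 1.4 Method

Let $e^{S(\ell,t)}$ be the factor by which the length scale $\ell$ is compressed along the wall near $X(t)$. Let $\ddot J=e^S$, and use the scale variable $m=\mathrm{const}-\ell^\alpha/\alpha$. The leading-order system of [1] amounts to $\partial_mS\asymp J$.

We do not linearize around a solution of this system. We show instead that it implies a Riccati inequality *in the scale variable*, $\partial_mJ\gtrsim J^2$. So the mere existence of the solution forces $\ell^\alpha J\lesssim\alpha$. This bound limits the lifespan, and it also makes the neglected terms small.

Several ingredients come from earlier work. The use of small $\alpha$ is from [11], the anisotropy from [1], and the leading part of the Biot–Savart law from [18]. The picture of outer scales straining inner ones is as in [17], and a Lagrangian alternative to profile stability appears in [13]. We also use regularity along a vector field, as for vortex patches [19], and an Osgood weight, as in Yudovich's uniqueness proof.

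Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the objects fixed before Theorem 1. They never depend on $\alpha$ or on the number $N$ introduced in Section 4. We choose $N$ large and then $\alpha$ small. The symbol $o(1)$ refers to $\alpha\to0$ and is uniform in all other variables.

## 2. The moving frame

Set
$$t_0=\alpha^{3/4},\qquad \ell_0=\alpha^2,\qquad \Lambda=\operatorname{diag}(-1,1).$$
Note that $\ell_0^\alpha\asymp1$. **We shift time so that the data are given at $t=t_0$.** We also divide $\theta$ by $c(1+\alpha)$ and multiply $g$ by the same number, which preserves (1.1).

Use Cartesian coordinates with origin $X(t)$ and axes $e_1=\tau$, $e_2=n$. Let $U$ be the velocity relative to this frame, and $(\nabla U)_{ij}=\partial_jU_i$. We still write $D$ for the rigidly moving domain. Spatial integrals are over $D$.

Equations (1.1) keep their form, and $U(0,t)=0$. The flow preserves the tangent line at the origin, so
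$$\nabla U(0,t)\ \text{ is upper triangular.}\tag{2.1}$$

Write $\nabla\theta_0=f+h$, where $f=\nabla(\chi|a|^{1+\alpha})/(1+\alpha)$. Then $f(a)=|a|^{\alpha-1}a$ near $0$, $|\nabla f|\lesssim|a|^{\alpha-1}$ and $\|f\|_{C^\alpha}\lesssim1$. The hypotheses give $|h|+|\zeta_0|\lesssim1$, $h_1(0)=0$, and
$$|h(a)-h(a')|+|\zeta_0(a)-\zeta_0(a')|\lesssim\alpha|a-a'|^\alpha\quad\text{for }|a-a'|\le\alpha.\tag{2.2}$$

Let $Q$ be a compact neighbourhood of $Q_0$ in $\overline D$, avoiding the axis in case (Ax). Fix $K_0\ge1+2|Q|^{1/8}(\|\zeta_0\|_\infty+\|\nabla\theta_0\|_\infty)$, uniformly over our data.

**Lemma 4.** *There is $K\ge1$ such that the following holds as long as $t-t_0\le1/K$ and $\|\zeta\|_{L^8}+\|\nabla\theta\|_{L^8}\le K_0$. The supports of $\zeta$ and $\theta$ stay in $Q$,*
$$|\operatorname{div}U|+\|g\|_{C^{1/2}}\lesssim1,\qquad g_1(0,t),\,b(0,t)\in[1/K,K],$$
*and*
$$\nabla U(x)=\int\mathcal K(x,y)\big(\zeta(y)-\zeta(x)\big)dy+\zeta(x)M(x)+V(x),\qquad\|M\|_{C^{1/2}}+\|V\|_{C^{1/2}}\lesssim1.\tag{2.3}$$
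*The kernel has these properties.*

* **(K1)** *$|\mathcal K(x,y)|\lesssim|x-y|^{-2}$. If $|x-y|\ge2|x-x'|$, then $|\mathcal K(x,y)-\mathcal K(x',y)|\lesssim|x-x'||x-y|^{-3}$.*
* **(K2)** *$\big|\int_{|y-x|>d}\mathcal K(x,y)dy\big|\lesssim1$ for all $d>0$.*
* **(K3)** *$\mathcal K(0,y)=\frac2\pi b(0,t)\,y_1y_2|y|^{-4}\Lambda+O(|y|^{-1})$.*
* **(K4)** *Let $\Gamma=-\frac1{2\pi}\log|\cdot|$. If $|x|\le\ell_0$, $B(x,|x|/2)\subset D$ and $|y-x|\le|x|/4$, then*
$$\mathcal K(x,y)=b(x)(\nabla\nabla^\perp\Gamma)(x-y)+O(|x|^{-1}|x-y|^{-1}).$$

*Proof.* Work first in the fixed frame, for as long as the supports lie in $Q$. The kinetic energy is bounded: it is conserved in (In) and (Ax), and $\frac d{dt}\|u\|_2\lesssim\|\theta_0\|_2$ in (Bq).

Take a compactly supported cutoff $\chi_1$ on $\overline D$, equal to $1$ near $Q$ and vanishing near the axis. Take a bounded smooth open set $D'\subset D$ that agrees with $D$ near $\operatorname{supp}\chi_1$. Let $G$ be its Dirichlet Green function.

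Near $Q$, the field $u-\chi_1\nabla^\perp G[\omega]$ is curl-free and tangent to the wall. Its divergence is $0$, or $-u^R/R$ in case (Ax). Local div–curl estimates bound it first in $W^{1,8}$ and then in $C^{1,1/2}$. Away from $Q$, the function $G[\omega]$ is harmonic and $u$ is divergence- and curl-free (in three dimensions for (Ax)), so the same bound holds there.

In particular $|u|+|\operatorname{div}u|\lesssim1$. Hence the supports stay in $Q$ for a fixed time, and the frame rotates at a bounded rate. We obtain (2.3) with
$$\mathcal K=\chi_1(x)\,\nabla_x\nabla_x^\perp G(x,y)\,\chi_1(y)b(y),\qquad M=\chi_1\nabla\nabla^\perp G[\chi_1b].$$
The rotation of the frame adds a bounded constant matrix to $V$.

Near a wall point, $G$ is the pullback of the half-plane Green function by a conformal map, plus a smooth function. This and interior estimates give the standard bounds $|\nabla_x^iG|\lesssim|x-y|^{-i}$ for $i=1,2,3$, and hence (K1).

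Normalize the conformal map to be $y+O(|y|^2)$. In the half-plane, at $x=0$, one has $\partial_1^2G=\partial_2^2G=0$ and $\partial_1\partial_2G=\frac2\pi y_1y_2|y|^{-4}$. This gives (K3). For (K4), note that $\nabla_x(G-\Gamma)$ is harmonic and $O(1/|x|)$ on $B(x,|x|/2)$.

For (K2), let $\varphi$ be a bump function of width $d$ equal to $1$ near $x$. Then $|\nabla G[\chi_1b\varphi]|\lesssim d$, and rescaled Schauder estimates give $|\nabla^2G[\chi_1b\varphi](x)|\lesssim1$. Subtracting from $M(x)$ bounds $\int\mathcal K(1-\varphi)$. By (K1) we may pass to the sharp cutoff.

The claims about $b$ and $g$ are immediate for (Bq) and (Ax), because $W^{1,8}\subset C^{1/2}$ and $\theta(X(t),t)$ is constant. For (In), with the unnormalized density,
$$\Delta p=\theta^{-1}\nabla\theta\cdot\nabla p-\theta\operatorname{tr}(\nabla u)^2,\qquad\partial_np=-\theta k|u|^2,\qquad\|\nabla p\|_2\lesssim\|u\cdot\nabla u\|_2.$$
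The Neumann estimate gives $\|\nabla p\|_{W^{1,4}}\lesssim1+\|\nabla p\|_{L^8}$. Interpolation then gives $\|\nabla p\|_{W^{1,4}}\lesssim1$, so $\|g\|_{C^{1/2}}\lesssim1$. It also follows that $u(X(t),t)$, and therefore $g_1(0,t)$, changes at a bounded rate. ∎

We use two elementary facts about paths in $\overline D$. Nearby points $x,x'$ are joined by a path of length at most $1.1|x-x'|$. A point $x$ near $0$ is joined to $0$ by a *radial path* $y(s)$, $0\le s\le|x|$, with $|y(s)|\asymp s$ and $|y'|\lesssim1$.

## 3. A Riccati inequality across scales

Put $\tilde\zeta=\zeta-\zeta(0,t)$. For $0<r\le\ell_0$ and $t\ge t_0$, define
$$\sigma(r,t)=\frac{2b(0,t)}\pi\int_{\{\beta:\,re^{i\beta}\in D\}}\cos\beta\sin\beta\;\tilde\zeta(re^{i\beta},t)\,d\beta,\qquad\lambda(r,t)=\int_r^{\ell_0}\sigma(r',t)\frac{dr'}{r'}.$$
Set $\sigma=\lambda=0$ for $0\le t<t_0$. Since $\zeta\in C^\alpha$, the value $\lambda(0,t)$ is finite.

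For $0<\ell\le\ell_0$, define $S(\ell,t)$ by
$$\dot S=\lambda(\ell e^{-S},t)+\min(t,t_0)\frac{\ell_0^\alpha-\ell^\alpha}\alpha,\qquad S(\ell,0)=0.\tag{3.1}$$
The last term is at most $\alpha^{-1/4}$. Its only purpose is to dominate the initial vorticity. Define
$$\mu=e^S,\quad r(\ell,t)=\frac\ell\mu,\quad J=\int_0^t(t-s)\mu\,ds,\quad H=\frac{\ell^\alpha J}\alpha,\quad q=\ell^\alpha\dot J=\alpha\dot H,\quad\kappa=\frac{\dot J}J.$$
The function $\xi=1-\ell\partial_\ell S=\partial\log r/\partial\log\ell$ satisfies
$$\nu:=\dot\xi=\sigma(r(\ell,t),t)\,\xi+\min(t,t_0)\ell^\alpha.\tag{3.2}$$
Thus $\xi>0$. Also $S(\ell_0,t)=0$, and $S$ is bounded on compact subintervals of the lifespan. So $\ell\mapsto r(\ell,t)$ is an increasing bijection of $(0,\ell_0]$.

**Lemma 5.** *Suppose that $c_1q\le\nu\le C_1q$ on $(0,\ell_0]\times[0,t_1]$, with $c_1>0$. Then the following hold there, with constants depending only on $c_1$ and $C_1$.*

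1. *$H\lesssim1$ and $t_1\lesssim\sqrt\alpha$.*
2. *The functions $\mu,\dot J,J$ are nondecreasing in $t$ and nonincreasing in $\ell$. Their logarithmic derivatives with respect to $\log\ell$ are $O(\alpha H)$. In particular $1\le\xi\le1+C\alpha$.*
3. *$0\le\dot S\lesssim\kappa$ and $\kappa\ge1/t$. Also $\kappa$ is nonincreasing in $\ell$.*
4. *With $j(s)=J(\ell,s)/J(\ell,t)$, one has $\int_0^t\mu\,j^{-1/4}ds\le2\dot J(\ell,t)$.*

*Proof.* Let $m=(\ell_0^\alpha-\ell^\alpha)/\alpha\in[0,\ell_0^\alpha/\alpha)$. The hypothesis says that
$$c_1\dot J\le\partial_m\dot S\le C_1\dot J,\qquad\text{and hence}\qquad c_1J\le\partial_mS\le C_1J.\tag{3.3}$$
This gives (2) and $\dot S\ge0$. Since $\ddot J=\mu$ is nondecreasing in time,
$$\dot J^2=2\int_0^t\ddot J\dot J\,ds\le2J\ddot J.\tag{3.4}$$
Therefore $\partial_t^2(J^2)\le6\mu J$. From $\partial_mJ=\int_0^t(t-s)\mu\,\partial_mS\,ds$ we obtain
$$\frac{c_1}6J^2\le\partial_mJ\le C_1J^2.\tag{3.5}$$
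The function $1/J$ is positive at every smaller scale, and the remaining $m$-interval has length $\ell^\alpha/\alpha$. So $1/J\ge c_1\ell^\alpha/(6\alpha)$, which is $H\le6/c_1$. Since $J(\ell_0,t)=t^2/2$, (1) follows.

By (3.4), $\dot J^2/J$ is nondecreasing in time. Hence $F_1(s):=\dot J(s)/\dot J(t)\le j(s)^{1/2}$. An integration by parts now gives (4).

For (3), note that $F_1$ and
$$F_2(s)=\frac{(t-s)\dot J(s)+J(s)}{J(t)}$$
are the distribution functions of the probability measures $\mu\,ds/\dot J(t)$ and $(t-s)\mu\,ds/J(t)$ on $[0,t]$. Convexity of $J$ gives $t-s\ge(J(t)-J(s))/\dot J(t)$. Hence
$$F_2-F_1\ge j(1-F_1)\ge j(1-j^{1/2}).$$
It follows that
$$\partial_m\log\kappa=\int\partial_mS\,(dF_1-dF_2)=\int_0^t(F_2-F_1)\,\partial_m\dot S\,ds\ge c_1J\int_0^1j(1-j^{1/2})\,dj=\frac{c_1J}{10}.$$
Thus $\partial_m\kappa\ge c_1\dot J/10\gtrsim\partial_m\dot S$. Integrating from $m=0$ gives $\dot S\lesssim\kappa$. The bound $\kappa\ge1/t$ is convexity of $J$. ∎

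## 4. The bootstrap

For $x\ne0$ let $\rho(x)=\min(|x|,\ell_0)$. The *label* of $(x,t)$ is the number $\ell$ with $r(\ell,t)=\rho(x)$. A function of $(\ell,t)$ is evaluated at $(x,t)$ through this label. Define
$$L(t)=\nabla U(0,t)-\lambda(0,t)\Lambda,\qquad E(x,t)=\nabla U(x,t)-L(t)-\lambda(\rho(x),t)\Lambda.$$
By (2.1), $L$ is upper triangular. For a large constant $N$, define the weights
$$\Theta=H+\frac t{\sqrt\alpha},\quad A=Ne^{N\Theta},\quad\varepsilon=\alpha^{\frac1{10}e^{-N\Theta}},\quad\delta=\frac{\varepsilon}{N\log(1/\varepsilon)},\quad w=\frac{\dot H}{r^\alpha}=\frac{\mu^\alpha\dot J}\alpha.$$

The bootstrap hypotheses on $[t_0,t_1]$ are:

* **(B0)** $\|\zeta\|_{L^8}+\|\nabla\theta\|_{L^8}\le K_0$ and $|L|\le\alpha^{-1/4}$.
* **(B1)** $q/(4K^2)\le\nu\le2K^2q$.
* **(B2)** $|E|\le\varepsilon\dot H$.
* **(B3)** $|\nabla U(x)-\nabla U(x')|\le\big((Aw)(x)+(Aw)(x')\big)|x-x'|^\alpha$ for $x,x'\neq0$.

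**Proposition 6.** *For $N$ large and $\alpha$ small, (B0)–(B3) hold throughout the lifespan.*

Sections 5 and 6 show that these hypotheses imply the same bounds with a fixed strict margin. We first explain why that suffices.

*Starting the argument.* On $[0,t_0]$ we have $S=O(\alpha^{1/2})$ and $\dot J=(1+o(1))t$. By (2.2), $|\sigma(r,t_0)|\lesssim\alpha r^\alpha$. Hence $\nu=(1+o(1))q$ on $[0,t_0]$. The $L^8$ bound holds at $t_0$. The remaining hypotheses are used below only inside time integrals over $[t_0,t_1]$, so the argument with $t_1=t_0$ proves them at $t_0$.

*Continuity.* On a compact subinterval of the lifespan, $U$ is Lipschitz and $D_t\zeta$, $D_t\nabla U$ are bounded in $C^\alpha$. So along pairs of trajectories, $\log|x-x'|$ and the $\alpha$-Hölder difference quotients of $\zeta$ and $\nabla U$ are uniformly Lipschitz in time. Taking $x'=0$ shows that $\sigma/r^\alpha$ is bounded and uniformly continuous in $(\log r,t)$. Hence the ratios of the two sides in (B1)–(B3), taken at fixed $\ell$ or along trajectories, are equicontinuous in time. The quantities in (B0) are continuous. A strict margin therefore extends the hypotheses past $t_1$.

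Assume now (B0)–(B3). Lemma 5 applies and gives $t_1\lesssim\sqrt\alpha$, so Lemma 4 applies too. We have $\Theta\lesssim1$, $\mu\ge1$ and $t\le\dot J\le t\mu$. For $t\ge t_0$ it follows that
$$|\sigma|\lesssim q,\qquad\dot H\ge\alpha^{-1/4}\ell^\alpha,\qquad\dot H+\frac{\dot J}{\alpha\mu}\lesssim\dot\Theta,\qquad\alpha^{1/5}\le\delta\le\varepsilon=o(1).\tag{4.1}$$
Since $dA/d\Theta=NA$ and $d\varepsilon/d\Theta=N\varepsilon\log(1/\varepsilon)$, at fixed $\ell$ we have
$$\int_0^tA\dot\Theta\,ds\le\frac{A(t)}N,\qquad\int_0^t\varepsilon\dot\Theta\,ds\le\delta(t).\tag{4.2}$$

Finally, each of $\mu,\dot J,H,q,w,A,\varepsilon,\delta$ is *slowly varying*: its logarithmic derivative with respect to $\log r$ is $o(1)$. This follows from Lemma 5(2) and $N\alpha\log(1/\alpha)=o(1)$. In particular, the average of such a weight over a ball $B(0,r)$ or along a radial path is bounded by a constant times its value at the outer radius.

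## 5. Transport estimates

Fix $t\in[t_0,t_1]$ and $\ell$, and put $r=r(\ell,t)$. Let $x$ be any point with $r/2\le\rho(x)\le2r$. Let $x(s)$ be the trajectory with $x(t)=x$, and let $a=x(t_0)=:\Phi(x,t)$.

In this section $\mu(s)$, $H(s)$ and the other weights are evaluated at the **fixed** label $\ell$, and $j(s)=J(s)/J(t)$. Outside time integrals, an omitted time argument means $t$.

**Lemma 7.** *For $t_0\le s\le t$ we have*
$$r\mu(s)/\mu(t)\lesssim\rho(x(s))\lesssim\ell/\mu(s).\tag{5.1}$$
*The values of $\dot H,w,A,\varepsilon$ at $(x(s),s)$ are bounded by a constant times their values at $(\ell,s)$. Moreover,*
$$\int_{t_0}^s\big|\lambda(\rho(x(s')),s')-\lambda(r(\ell,s'),s')\big|\,ds'\lesssim\alpha H(s)j(s)^{-1/4}\lesssim\alpha,\tag{5.2}$$
$$\int_{t_0}^t\big|\nabla U(x(s),s)-\dot S(s)\Lambda\big|\,ds\lesssim\delta.\tag{5.3}$$

*Proof.* Integrate (B2) along a radial path, using $|\sigma|\lesssim q\le\varepsilon\dot H$. For $|y|\le\ell_0$ this gives
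$$U(y)=\big(L+\lambda(|y|)\Lambda\big)y+O\big(|y|\,(\varepsilon\dot H)(y)\big).$$
Therefore, with the right side evaluated at $(x(s),s)$,
$$\Big|\frac d{ds}\log\rho(x(s))\Big|\le|\lambda|+\alpha^{-1/4}+C\varepsilon\dot H\lesssim\kappa.\tag{5.4}$$
The last inequality uses (3.1), Lemma 5(3), $\dot H=H\kappa$ and $\kappa\gtrsim\alpha^{-1/2}$.

Let $\Delta(s)=|\log(\rho(x(s))/r(\ell,s))|$. We claim that
$$\Delta\le C_2\big(1+\log(1/j)\big).$$
Suppose that this holds on $[s,t]$, and take $\alpha$ small depending on $C_2$ and $N$. At all labels between $\ell$ and the label of $x(s)$, slow variation bounds $H$, $q$ and $\varepsilon\dot H$ by $2j^{-1/8}$ times their values at $\ell$. By Lemma 5(2), the logarithms of $\mu,\dot J,J$ vary over these labels by
$$O\big(\alpha H(s)j^{-1/8}\Delta\big)=O(C_2\alpha),\tag{5.5}$$
because $H(s)=jH(t)\lesssim j$. So (5.4) gives $|\dot\Delta|\le C_3\kappa(\ell,s)$, with $C_3$ independent of $C_2$. Thus $\Delta\le\log2+C_3\log(1/j)$. The claim follows by continuity with $C_2=C_3+1$.

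The integrand in (5.2) is now $O(qj^{-1/8}\Delta)=O(qj^{-1/4})$. Since $q\,ds=\alpha H(t)\,dj$, (5.2) follows. In the same way, $\varepsilon\dot H$ has bounded integral along the trajectory. Integrating the first inequality of (5.4) gives
$$\big|\log\big(\rho(x(s))/\rho(x)\big)\big|\le S(t)-S(s)+C,$$
which is (5.1).

By (5.1), the label of $x(s)$ is $O(\ell)$. With (5.5), this gives $\Theta(x(s),s)\le\Theta(\ell,s)+C\alpha$ and the assertion about the weights. Now (5.3) follows from (B0), (B2), (3.1), (5.2) and (4.2). ∎

Consider the equations $\dot v=\nabla U\,v$ and $\dot v=-(\nabla U)^Tv$ along the trajectory. By (5.3), in either time direction,
$$\text{their propagators between times }s'\le s\text{ have norm }O\big(\mu(s)/\mu(s')\big).\tag{5.6}$$
Put $P(s)=\operatorname{diag}(\mu(s),1/\mu(s))$. Duhamel's formula, (5.3) and $P(t_0)=\mathrm{Id}+O(\alpha^{1/2})$ give
$$\nabla\Phi(x(s),s)=P(s)+O(\delta\mu(s)).\tag{5.7}$$
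Apply (5.6) and (5.7) to the points of a radial path, each with its own label, and integrate along the path. Since $|\partial\log\mu/\partial\log r|\lesssim\alpha$, we get
$$\Phi(x,t)=Px+O(\delta\ell),\qquad|x(s)|\lesssim\ell,\qquad\text{if }|x|\le2\ell_0.\tag{5.8}$$

**Lemma 8.** *Let $\eta(s)=\nabla\theta(x(s),s)$.*

**(a)** *We have $|\eta(s)|\lesssim\ell^\alpha\mu(s)+1/\mu(s)$ and $|\zeta(0,t)|\lesssim1$.*

**(b)** *If $|x|\le2\ell_0$, then $|\eta(t)-\nabla\theta(0,t)|\lesssim\ell^\alpha\mu$ and*
$$\eta_1(t)=\mu f_1(a)+O(\delta\ell^\alpha\mu),\qquad\tilde\zeta(x,t)=Z+W\cdot f(a)+O(\delta q).\tag{5.9}$$
*Here $Z=O(q)$ and $W=\int_{t_0}^tP(s)g(0,s)\,ds=O(\dot J)$ depend only on $(\ell,t)$.*

**(c)** *If $|x|\ge\ell_0$ and $\ell=\ell_0$, then for $|y-x|\le\ell_0/4$,*
$$\zeta(y,t)=Z'+W'\cdot f(\Phi(y,t))+O(\delta q),$$
*where $Z'$ and $W'=O(\dot J)$ do not depend on $y$.*

**(d)** *If $\rho(x)=r$ and $d=|x-x'|\le r/4$, then*
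$$|\nabla\theta(x)-\nabla\theta(x')|\lesssim\frac AN\ell^\alpha\mu\,(d/r)^\alpha,\qquad|\zeta(x)-\zeta(x')|\lesssim\frac ANq\,(d/r)^\alpha.$$

*Proof.* **(a), (b).** The normal derivative $h_2(0)$ is not small, so we separate its contribution. Define
$$v_\ell(s)=h_2(0)\exp\Big(-\int_{t_0}^s\big[L_{22}+\lambda(r(\ell,s'),s')\big]ds'\Big).$$
Then $|v_\ell|\lesssim1/\mu$ and
$$|\ell\partial_\ell v_\ell|\lesssim\alpha H/\mu=\ell^\alpha J/\mu\lesssim\alpha\ell^\alpha.$$
Hence the limit $v_0$ as $\ell\to0$ satisfies $|v_\ell-v_0|\lesssim\ell^\alpha$.

By (2.1) and $h_1(0)=0$, we have $\nabla\theta(0,s)=v_0(s)e_2$. This is where the linear condition of Theorem 1 enters. In particular,
$$\zeta(0,t)=\zeta_0(0)+\int_{t_0}^tg_2(0,s)v_0(s)\,ds=O(1).$$

Let $|x|\le2\ell_0$. Define $v$ like $v_\ell$, with $\rho(x(s'))$ in place of $r(\ell,s')$. By (5.2), $|v|\lesssim1/\mu$ and $v=v_\ell+O(\alpha\ell^\alpha j^{-1/4})$. Since $L$ is upper triangular, $\tilde\eta=\eta-ve_2$ solves
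$$\dot{\tilde\eta}=-(\nabla U)^T\tilde\eta-vE^Te_2,\qquad\tilde\eta(t_0)=f(a)+O(\alpha\ell^\alpha).$$
By (5.6), (4.1) and (4.2), the forcing term contributes at most
$$C\mu(s)\int_{t_0}^s\varepsilon\dot H\mu^{-2}\,ds'\lesssim\delta\ell^\alpha\mu(s).$$
With (5.7), this gives
$$\eta(s)=v(s)e_2+P(s)f(a)+O(\delta\ell^\alpha\mu(s)).$$
The claims about $\eta$ follow. For $|x|>2\ell_0$ we have $\ell^\alpha\asymp1$, and (a) follows directly from (5.6).

Insert the formula for $\eta$ into $\zeta(x,t)=\zeta_0(a)+\int_{t_0}^tg\cdot\eta\,ds$. We make three replacements:

* Replacing $g(x(s),s)$ by $g(0,s)$ costs $O(\ell^{1/2}\dot J)=O(\alpha q)$.
* Replacing $v$ by $v_\ell$ costs $O(\alpha q)$, by Lemma 5(4).
* Replacing $\zeta_0(a)$ by $\zeta_0(0)$ costs $O(\alpha\ell^\alpha)=O(\alpha^{1/4}q)$.

This proves (5.9), with $Z=\int_{t_0}^tg_2(0,s)(v_\ell-v_0)\,ds$.

**(c).** Here $\mu=1$ and $q\asymp t$. The trajectories of $x$ and $y$ stay $O(\ell_0)$ apart, so the values of $g$ on them differ by $O(\alpha)$. By (5.7) and (2.2),
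$$\nabla\theta(y(s),s)=f(\Phi(y,t))+h(a)+O(\delta),\qquad\zeta_0(\Phi(y,t))=\zeta_0(a)+O(\alpha).$$
Integrating (1.1) proves (c).

**(d).** Put $d(s)=|x(s)-x'(s)|$ and $B=(d\mu(t))^\alpha=\ell^\alpha(d/r)^\alpha$. Applying (5.6) along a short path from $x$ to $x'$ gives $d(s)\lesssim d\mu(t)/\mu(s)$. So the initial values of $\nabla\theta$ differ by $O(B)$, and those of $\zeta$ by $O(\alpha B)$.

By (B3) and Lemma 7, the values of $\nabla U$ on the two trajectories differ by $O(A(s)\dot J(s)B/\alpha)$. Duhamel's formula, (a), (4.1) and (4.2) give
$$|\nabla\theta(x(s),s)-\nabla\theta(x'(s),s)|\lesssim\mu(s)B\Big(1+\int_{t_0}^sA\frac{\dot J}\alpha\big(\ell^\alpha+\mu^{-2}\big)ds'\Big)\lesssim\frac AN\mu(s)B.$$
The values of $g$ differ by $O(d(s)^{1/2})=O(B)$. Integrating (1.1) finishes the proof. ∎

## 6. Closing the bootstrap

Fix $t\in[t_0,t_1]$. Lemma 8 and slow variation give
$$|\tilde\zeta(y)|\lesssim q(y)\lesssim(\ell_0/|y|)^{1/10}\ \ \text{for }|y|\le2\ell_0,\qquad|\tilde\zeta(y)|\lesssim1\ \ \text{for }|y|\ge\ell_0.\tag{6.1}$$

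### Improvement of (B0)

For $|y|\ge\ell_0$, (5.7) gives $|\nabla\theta|\le(1+o(1))\|\nabla\theta_0\|_\infty$ and $|\zeta|\le\|\zeta_0\|_\infty+o(1)$. For $|y|<\ell_0$, both functions are $O((\ell_0/|y|)^{1/10})$, which has $L^8$ norm $o(1)$. This improves the $L^8$ bound. By (2.3), (K3) and (6.1),
$$|L|\lesssim\log(1/\alpha).\tag{6.2}$$

### Improvement of (B1)

Let $r=r(\ell,t)$ and $y=re^{i\beta}$. The arc defining $\sigma$ differs from $(0,\pi)$ by $O(r)$. Insert (5.9) into the definition of $\sigma$. The constant $Z$ contributes $O(rq)$.

Where $|\cos\beta|\ge\sqrt\delta$, (5.8) gives $f(\Phi(y))=f(Py)+O(\sqrt\delta\,\ell^\alpha)$. The other angles contribute $O(\delta q)$. The function $f_2(Py)$ is even in $y_1$, so it contributes nothing on $(0,\pi)$. Therefore
$$\sigma=b(0,t)\,I\,W_1\ell^\alpha+o(1)q,\qquad I=\frac2\pi\int_0^\pi\frac{\cos^2\beta\,\sin\beta\;d\beta}{(\cos^2\beta+\mu^{-4}\sin^2\beta)^{(1-\alpha)/2}}\in\Big[\frac4{3\pi},\frac2\pi\Big].$$
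The number $W_1$ lies between $K^{-1}$ and $K$ times $\dot J(t)-\dot J(t_0)$. Also $\xi=1+o(1)$ and $\dot J(t_0)=(1+o(1))t_0$. Hence (3.2) gives
$$\frac q{3K^2}\le\nu\le\frac32K^2q.$$

### Improvement of (B2)

Evaluate all weights at $x$, and write $\rho=\rho(x)$. Let $\varphi$ be a cutoff equal to $1$ on $B(x,\rho/8)$ and supported in $B(x,\rho/4)$, with $|\nabla\varphi|\lesssim1/\rho$. Put
$$\mathcal I=\int\mathcal K(x,y)\varphi(y)\big(\zeta(y)-\zeta(x)\big)dy.$$

**Step 1: $E=\mathcal I+O(\delta\dot H)$.**

If $|x|\ge\ell_0$, then (2.3), (K1), (6.1) and (6.2) give $E=\mathcal I+O(\log(1/\alpha))$. This suffices by (4.1).

If $|x|<\ell_0$, consider the part of (2.3) weighted by $1-\varphi$. By (K2), replacing $\zeta(x)$ by $\zeta(0)$ costs $O(q)$. The region $|y|<2\rho$ contributes $O(q)$. On $|y|\ge2\rho$, replacing $\mathcal K(x,y)$ by $\mathcal K(0,y)$ costs $O(q+\rho/\ell_0)$. Subtracting (2.3) at the origin, we get
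$$\nabla U(x)-\nabla U(0)=\mathcal I-\int_{|y|<\rho}\mathcal K(0,y)\tilde\zeta(y)\,dy+O\big(q+(\rho/\ell_0)^{1/2}\big).$$
By (K3), the integral equals $(\lambda(0)-\lambda(\rho))\Lambda+O(q)$. Finally $q=\alpha\dot H$ and $(\rho/\ell_0)^{1/2}\lesssim\ell^\alpha\le\alpha^{1/4}\dot H$. This proves Step 1.

**Step 2: the remainder.**

By Lemma 8(b) or (c), on $\operatorname{supp}\varphi$ we can write
$$\zeta=\mathrm{const}+F+\mathcal R,\qquad F=W\cdot f\circ\Phi,\qquad|W|\lesssim\dot J,\qquad|\mathcal R|\lesssim\delta q.$$
By (5.7),
$$|F(y)-F(x)|\lesssim q\,(|y-x|/\rho)^\alpha.\tag{6.3}$$
By Lemma 8(d), $\mathcal R$ satisfies (6.3) with an additional factor $A$. Its contribution to $\mathcal I$ is therefore at most
$$Cq\int_0^1\min(\delta,As^\alpha)\frac{ds}s=C\dot H\delta\Big(1+\log\frac A\delta\Big).\tag{6.4}$$

**Step 3: $F$ contributes $O(\delta\dot H)$.**

Suppose first that $|x|\ge\ell_0$ or $|x_1|\ge\rho/2$. By (5.1) or (5.8), $|\Phi|\gtrsim\ell$ on $B(x,0.3\rho)\cap D$. So $|\nabla F|\lesssim\dot J\ell^{\alpha-1}\mu=q/\rho$ there, and the contribution is $O(q)$.

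Otherwise $B(x,\rho/2)\subset D$, and (K4) applies. Away from the origin $\partial_1^2\Gamma=-\partial_2^2\Gamma$, so each entry of $\nabla\nabla^\perp\Gamma$ has the form $\pm\partial_2\partial_i\Gamma$. Up to errors $O(q)$, we must therefore estimate
$$\int\partial_2\Psi(y)\,\big(F(y)-F(x)\big)dy,\qquad\Psi(y)=\varphi(y)(\partial_i\Gamma)(x-y).$$

Let $Y=\mu^{-1}\nabla^\perp\Phi_1$, with $\mu$ frozen at $x$. This field is divergence-free, and $Y=e_2+O(\delta)$ by (5.7). By (6.3), replacing $\partial_2\Psi$ by $Y\cdot\nabla\Psi$ costs $O(\delta q/\alpha)=O(\delta\dot H)$. Integration by parts then leaves $-\int\Psi\,Y\cdot\nabla F\,dy$. The boundary term at $y=x$ vanishes by (6.3).

Now $Y\cdot\nabla\Phi=(0,\mu^{-1}\det\nabla\Phi)$. The determinant is bounded because $\operatorname{div}U$ is bounded. By (5.1), $|\Phi|\gtrsim\rho/\mu$ on $\operatorname{supp}\varphi$. Hence
$$|Y\cdot\nabla F|\lesssim\dot J(\rho/\mu)^{\alpha-1}\mu^{-1}\le q/\rho.$$
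Since $\int|\Psi|\lesssim\rho$, the remaining integral is $O(q)$. This proves Step 3.

For small $\alpha$ we have $1+\log(A/\delta)\le2\log(1/\varepsilon)$. The three steps give
$$|E|\le\frac CN\,\varepsilon\dot H,\tag{6.5}$$
which improves (B2) when $N$ is large.

### Improvement of (B3)

Let $d=|x-x'|$, $\rho=\rho(x)$ and $\rho'=\rho(x')$, with $\rho'\le\rho$.

Suppose that $d\ge\rho/20$. Since $w$ is nonincreasing in the radius,
$$|\lambda(\rho')-\lambda(\rho)|\lesssim\alpha\int_{\rho'}^\rho w(r)r^{\alpha-1}dr\le w(x')\rho^\alpha.$$
Together with (6.5) and $\dot H=wr^\alpha$, this gives $|\nabla U(x)-\nabla U(x')|\lesssim(w(x)+w(x'))d^\alpha$.

Suppose that $d<\rho/20$. Subtract the two formulas (2.3) and split the integrals at $|y-x|=2d$. By Lemma 8(d), the two inner integrals are at most
$$C\frac AN\frac q\alpha(d/\rho)^\alpha=C\frac ANwd^\alpha.$$
The outer part is
$$\int_{|y-x|>2d}\big(\mathcal K(x,y)-\mathcal K(x',y)\big)\big(\zeta(y)-\zeta(x')\big)dy+\big(\zeta(x')-\zeta(x)\big)\int_{|y-x|>2d}\mathcal K(x,y)\,dy.$$
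Use (K1) and (K2), with Lemma 8(d) on $B(x,\rho/4)$ and (6.1) outside it. The outer part is then at most $C(A/N)q(d/\rho)^\alpha+Cd/\ell_0$. The terms $\zeta M$ and $V$ add at most $C(A/N)q(d/\rho)^\alpha+Cd^{1/2}$. Here $d/\ell_0+d^{1/2}\lesssim d^\alpha$ and $w\ge1$.

Since $A/N\ge1$, in both cases (B3) holds with its right side multiplied by $C/N$. Fix $N$ large, and then $\alpha_0$ small. Proposition 6 is proved. ∎

## 7. Proof of Theorem 1

By Proposition 6 and Lemma 5(1), the maximal time satisfies $T\lesssim\sqrt\alpha$. This proves blowup.

### The singular set

The label of a point is at least $\rho(x)$, so Lemma 5(2) gives $\mu\le(\ell_0/\rho)^{C\alpha}$. Assertion (3) now follows from (B0), (B2), (B3), the bound $|\sigma|\lesssim q$, and Lemma 8(a),(d).

### The lifespan

Let a subscript $*$ denote the monotone limit as $\ell\to0$. Suppose that $J_*$ stayed bounded as $t\to T$. By (3.3), $\mu$ and $w$ would stay bounded too. Then (B0)–(B3) and Lemma 8 would bound $(u,\theta)$ in $C^{1,\alpha}$, contradicting maximality. So $J_*\to\infty$.

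Integrating (3.5) gives
$$\frac1{J(\ell,t)}-\frac1{J_*(t)}\asymp\frac{\ell^\alpha}\alpha.$$
Take $\ell=\ell_0$ and let $t\to T$. This gives $T^2\asymp\alpha$. Since $t_0=o(\sqrt\alpha)$, assertion (1) follows.

### The rates

Let $T/2\le t<T$. Define $\hat\ell\le\ell_0$ by $\hat\ell^\alpha=\ell_0^\alpha J(\ell_0,t)/J_*(t)$. Then $\hat\ell^\alpha J_*(t)/\alpha\asymp1$. By (3.3), at time $t$ the values of $\mu,\dot J,J$ at $\hat\ell$ are comparable to their limits. Hence
$$H(\hat\ell,t)\asymp1,\qquad\kappa(\hat\ell,t)\asymp\kappa_*(t).\tag{7.1}$$

At every label,
$$\mu\asymp\kappa\dot J.\tag{7.2}$$
The lower bound is (3.4). For the upper bound, (3.3) gives $\dot S(s)\lesssim\dot S(t)$ for $s\le t$. Thus $\mu=1+\int_0^t\mu\dot S\,ds\lesssim1+\kappa\dot J\lesssim\kappa\dot J$.

We claim that
$$\kappa_*(t)\asymp\frac1{T-t}.\tag{7.3}$$
The function $H(\hat\ell,\cdot)$ is convex and bounded up to time $T$. So $(T-t)\dot H(\hat\ell,t)\lesssim1$, which is the upper bound.

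For the lower bound, suppose that $T-t\le c_0/\kappa_*(t)$ with $c_0\le1$. As long as $S_*(t')\le S_*(t)+1$, we have $\mu(\ell,t')\le e\mu(\ell,t)$ for all $\ell$, because $\dot S\le\dot S_*$. By (7.2), $\dot J(\ell,t')\lesssim\dot J(\ell,t)$. By (3.3), $\dot S_*(t')\lesssim\dot S_*(t)\lesssim\kappa_*(t)$. If $c_0$ is small, $S_*$ therefore stays bounded up to $T$. This contradicts $J_*\to\infty$ and proves (7.3).

By (7.2), $q=\alpha H\kappa$ and $\ell^\alpha\mu\asymp\alpha H\kappa^2$. The upper bounds in assertion (2) follow from
$$|\nabla U|\lesssim\kappa_*,\qquad|\zeta|\lesssim1+q,\qquad|\nabla\theta|\lesssim1+\ell^\alpha\mu.$$
The lower bounds come from the label $\hat\ell$ and (7.1):

* Since $t_0=o(\dot J)$, (B1) and (3.2) give $\|\zeta\|_\infty\gtrsim\sigma(r(\hat\ell,t),t)\gtrsim\alpha\kappa_*$.
* At a wall point with $|x|=r(\hat\ell,t)$, (5.8) and (5.9) give $|\partial_1\theta|\asymp\hat\ell^\alpha\mu\asymp\alpha\kappa_*^2$.
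* We have $\dot S_*\gtrsim\int_0^{\hat\ell}q\,d\ell/\ell\gtrsim\kappa_*$. Also $\nabla U(0,t)=\dot S_*\Lambda+O(\alpha^{-1/4})$ and $\kappa_*\gtrsim\alpha^{-1/2}$. Hence $|\nabla U(0,t)|\gtrsim\kappa_*$.

Finally, $b\asymp1$ on $Q$, and $|\nabla u|$ differs from $|\nabla U|$ by $O(1)$. With (7.3), this proves assertion (2) and completes the proof. ∎
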